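\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\s}{\mathfrak s}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ord}{\operatorname{ord}}
\title{$4$ powers of $2$ in the Linnik--Goldbach problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove, without any hypothesis, that every large even integer is a sum of two
primes and $4$ powers of $2$. If the primes have level of distribution $9/10$,
then $3$ powers are enough.
\end{abstract}

\section{Introduction}

The Linnik--Goldbach problem is to find the least $K$ for which
\begin{equation}\label{eq:linnik}
N=p_1+p_2+2^{\nu_1}+\dots+2^{\nu_k}
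\end{equation}
is soluble, with $k\le K$, for all large even $N$. Linnik~\cite{Lin} showed
that such a $K$ exists. Table~\ref{tab} lists the recent bounds. The best are
those of Li and Liu~\cite{LL}, who also announce $K=5$ unconditionally.
Yu~\cite{Yu} reports a formal proof of the generalised Riemann hypothesis (GRH)
and notes that this too would give $K=5$. We use neither GRH nor a zero-free
half-plane.

\begin{table}[htbp]
\centering\small
\caption{Admissible values of $K$.}\label{tab}
\begin{tabular}{lrr}
\toprule
Work & Unconditional & GRH\\
\midrule
Heath-Brown--Puchta~\cite{HP} & 13 & 7\\
Pintz--Ruzsa~\cite{PR} & 8 & 7\\
Johnston--Trudgian~\cite{JT}, with \cite{MPR} & 7 & 6\\
Li--Liu~\cite{LL} & 6 & 5\\
This paper & 4 & --\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:four}
Every sufficiently large even $N$ is a sum of two primes and $4$ powers of $2$.
Indeed, \eqref{eq:linnik} has $\gg N\log^2N$ solutions with $k=4$ and
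$2\le2^{\nu_j}\le N^{5/6}$.
\end{theorem}

We say that the primes have level of distribution $\theta$ if the
Bombieri--Vinogradov estimate holds for moduli up to $N^{\theta'}$, for every
$\theta'<\theta$. Thus $\theta=1/2$ is known, and $\theta=1$ is the
Elliott--Halberstam conjecture, from which Johnston and Trudgian~\cite{JT}
deduced $K=4$. We have not obtained $K=3$ unconditionally, but we prove the
following.

\begin{theorem}\label{thm:three}
If the primes have level of distribution $9/10$, then every sufficiently large
even integer is a sum of two primes and $3$ powers of $2$.
\end{theorem}

The proof has two main steps. First, earlier work bounds the second moment of
$p+2^\nu$ by a sieve for prime pairs. We instead pair the primes with a repeated
average of themselves, and show that a Selberg weight does not correlate with
the square of this average. This gains one more factor of the dyadic sum on each
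side. Second, we estimate the sum over primes in mean square on the set where
the dyadic sum is large, using the binary digits of the points of that set.
Our set may have measure nearly $N^{-1/3}$. The pointwise bound given by GRH,
and the fourth moment bound in \cite{LL2}, require measure below $N^{-1/2}$.

Several ingredients come from earlier work. The reflection argument and the
exponential moment in Lemma~\ref{lem:moment} follow \cite{LL}. Residue classes
were used in Romanov's problem in \cite{ES}. The sieve correlations are computed
as in \cite{GY,GT}, and box norms over polylogarithmically many shifts appear
in \cite{TZ}. Treating bilinear sums over an exceptional set of frequencies by
the geometry of numbers is an idea of Maynard~\cite{May}.

Fix a large $w$, put $W=\prod_{p\le w}p$, and let $T$ be the order of $2$
modulo $W/2$. Let $L$ be the largest multiple of $T$ not exceeding
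$\frac56\log_2N$, and put $H=2^L$. Define
\[
\G a(n)=\frac1L\sum_{\nu=1}^La(n-2^\nu),\qquad
\langle a,b\rangle=\frac1N\sum_{n\in\mathbb Z}a(n)b(n),\qquad
\widehat a(\alpha)=\sum_na(n)e(n\alpha).
\]
The adjoint of $\G$ is $\G^*$. We write $\E_n$ for the mean over $n\bmod W$,
and $\E$ for the mean over independent exponents in $[1,L]$. A quantity is
$o^*(1)$ if the upper limit of its modulus as $N\to\infty$ tends to $0$ as
$w\to\infty$. In $\sum'$ the index is odd and squarefree, and $\ord(d)$ is the
order of $2$ modulo the odd part of $d$.

Section~\ref{sec:weights} reduces both theorems to one second moment, and
Section~\ref{sec:singular} evaluates the main terms. Section~\ref{sec:sieve}
contains the first step, and Sections~\ref{sec:large} and~\ref{sec:arcs} the
second. The theorems are proved in Sections~\ref{sec:four} and~\ref{sec:three}.

\section{Weighted representation functions}\label{sec:weights}

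Let $\Lambda_N=\Lambda1_{[1,N]}$ and $\varepsilon=10^{-8}$. Put
\[
g(n)=\frac W{\varphi(W)}1_{(n,W)=1},\qquad \s_j=\G^jg,\qquad
\psi=\frac1{\s_2+\varepsilon}.
\]
These functions have period $W$. They do not depend on $N$, since $T\mid L$.
Set
\[
f=(\Lambda-g)1_{[1,N]},\qquad u=\G^2f,\qquad B=\langle\psi u,u\rangle,\qquad
R_k=\frac1N\sum_n\Lambda_N(N-n)\,\G^k\Lambda_N(n).
\]
Proper prime powers contribute $o(1)$ to $R_k$. Hence, if $R_k\gg1$, then
\eqref{eq:linnik} has $\gg N(\log N)^{k-2}$ solutions with $1\le\nu_j\le L$.

\begin{lemma}\label{lem:reflect}
We have
\begin{align*}
\varepsilon^{-1}R_4&\ge\E_n\sqrt{\s_2(n)\s_2(N-n)}-B-2\sqrt\varepsilon-o(1),\\
\varepsilon^{-1/2}R_3&\ge\E_n\,\s_1(n)\sqrt{\s_2(N-n)}
-\sqrt{B\langle\G f,\G f\rangle}-\sqrt\varepsilon-o(1).
\end{align*}
\end{lemma}

\begin{proof}
Put $v=\sqrt\psi\,\G^2\Lambda_N\ge0$. The left sides are at least
$N^{-1}\sum v(n)v(N-n)$ and $N^{-1}\sum\G\Lambda_N(n)v(N-n)$. At all but $O(H)$
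points of $[1,N]$ we have $v=\sqrt\psi\,\s_2+\sqrt\psi\,u$ and
$\G\Lambda_N=\s_1+\G f$. Expand the products. The cross terms are $o(1)$ by the
prime number theorem modulo $W$, and Cauchy's inequality bounds the products of
the two remainders. In the main terms use
$0\le\sqrt{\s_2}-\sqrt\psi\,\s_2\le\sqrt\varepsilon$ and $\E_n\s_j=1$.
\end{proof}

\section{Singular-series averages}\label{sec:singular}

In this section and the next, implied constants and exponents $C$ are
independent of $w$ unless we indicate otherwise. For $h\ne0$ put
\[
\fb(h)=\prod_{p\mid h}\Bigl(1+\frac1p\Bigr),\qquad
\ft(h)=\frac1w+\sum_{p\mid h,\ p>w}\frac1p .
\]

\begin{lemma}\label{lem:romanov}
Fix $C\ge1$. Then $\sum'_dC^{\omega(d)}/(d\ord(d))<\infty$. Let $\Delta$ be a
fixed product of signed sums of powers of $2$, the exponents within each sum
being independent. Then
\[
\E\,1_{\Delta\ne0}\,\fb(\Delta)^C\ll1,\qquad
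\E\,1_{\Delta\ne0}\,\fb(\Delta)^C\ft(\Delta)=o^*(1).
\]
\end{lemma}

\begin{proof}
The first assertion is the Erd\H os--Tur\'an argument. Every odd $d$ with
$\ord(d)\le x$ divides $\prod_{j\le x}(2^j-1)$. So the sum of $C^{\omega(d)}/d$
over such squarefree $d$ is $O(\log^C2x)$, and partial summation applies.

Now let $|m|\le N$. For odd $d$ the congruence $2^\nu\equiv m\pmod d$ has at
most $L/\ord(d)+1$ solutions. The product $\Pi$ of the nonzero numbers
$m-2^\nu$ satisfies $\fb(\Pi)\ll\log L$. Therefore the mean of
$\fb(m-2^\nu)^C$ over $2^\nu\ne m$ is $\ll1+L^{-1}\log^CL$, and the mean of
$\ft(m-2^\nu)$ is at most $1/w+\sum_{p>w}1/(p\ord(p))+o(1)$. The lemma follows
by H\"older's inequality, because $\fb$ is submultiplicative, $\ft$ is
subadditive on products, and $\ft\ll\fb$.
\end{proof}

Let $z_q(a)$ be the mean of $e(a2^\nu/q)$ over a period, and put
\[
A_j=\sideset{}{'}\sum_{q>1}\frac1{\varphi(q)^2}\sum_{(a,q)=1}|z_q(a)|^{2j}.
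\]
By \cite[Proposition 3.2]{LL}, $2(1+A_j)$ is the limiting mean of the prime
pair singular series $\mathfrak S$ over the nonzero differences of two sums of
$j$ powers of $2$. Khalfalah and Pintz~\cite[Theorem 2]{KP} proved (see also
\cite[Section 3.1]{JT}) that
\begin{equation}\label{eq:KP}
A_1<0.2793,\qquad A_2<0.0555.
\end{equation}

\begin{lemma}\label{lem:local}
For even $N$,
\[
\E_n\sqrt{\s_2(n)\s_2(N-n)}>0.9306,\qquad
\E_n\,\s_1(n)\sqrt{\s_2(N-n)}>1.198 .
\]
\end{lemma}

\begin{proof}
The functions $\s_j$ vanish at even $n$. The Fourier coefficient of $g$ at a
reduced fraction $a/q$ with $q\mid W$ is $\mu(q)/\varphi(q)$. So on the odd
classes $\s_j/2$ has mean $1$, and its variance is the part of $A_j$ with
$q\mid W$.

For $0\le x\le y$ we have
$(\sqrt y-\sqrt x)^2\le\frac54((x-1)^2+(y-1)^2)$. If $x\le1\le y$, this follows
from $\sqrt y-\sqrt x\le(1-x)+\frac12(y-1)$ and Cauchy's inequality. Otherwise
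$\sqrt y-\sqrt x\le\max(|x-1|,|y-1|)$. Since
$2\sqrt{xy}=x+y-(\sqrt y-\sqrt x)^2$, the first mean is at least
$1-\frac54A_2$.

Also $\sqrt y\ge1+\frac12(y-1)-\frac12(y-1)^2$ and $|\sqrt y-1|\le|y-1|$. Hence
the second mean is at least $\sqrt2\,(1-\frac12A_2-\sqrt{A_1A_2})$. Now use
\eqref{eq:KP}.
\end{proof}

\section{A sieve inequality for dyadic averages}\label{sec:sieve}

Put $F=\G^{*2}(\psi u)$, so that $B=\langle f,F\rangle$.

\begin{proposition}\label{prop:sieve}
Suppose that the primes have level of distribution $\theta\in[1/2,1)$, and fix
$V>9-8\theta$. Then
\[
B\le\bigl(V\langle gF,F\rangle+o^*(1)\bigr)^{1/2}+o^*(1).
\]
\end{proposition}

Fix a small $\kappa>0$, and put $r_1=\frac18-\kappa$ and $r_2=\theta-\frac18$.
Let $\varpi_i$ be a smooth probability density supported on $[r_i-\kappa,r_i]$,
and let $\chi_i(t)=\int\max(s-t,0)\varpi_i(s)\,ds$ for $t\ge0$. With
$\Lambda^{(R)}(n)=\sum_{d\mid n,\,d\le R}\mu(d)\log(R/d)$, define
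\[
\lambda_i(n)=\int\Lambda^{(N^s)}(n)\varpi_i(s)\,ds
=\log N\sum_{d\mid n}\mu(d)\chi_i\Bigl(\frac{\log d}{\log N}\Bigr).
\]
Put $a=\chi_1(0)=\int_0^\infty\chi_1'\chi_2'$ and
$a'=\int_0^\infty\chi_1'^2\le a$, and
\[
\Omega=\frac{\lambda_1^2}{a'\log N},\qquad
\rho=\frac{\lambda_1\lambda_2}{a\log N}.
\]
We restrict $\Omega$, $\rho$, $\Omega-g$ and $\rho-g$ to $[1,N]$.

\begin{lemma}\label{lem:corr}
Let $h_i\ll H$, and let $\Delta$ be the product of the nonzero differences
$h_i-h_j$ with $i<j$.

\emph{(a)} If $k\le4$ and $h_1,\dots,h_k$ take $j$ distinct values, then
\[
\sum_n\prod_{i\le k}\Omega(n+h_i)\ll NL^{k-j}\fb(\Delta)^C.
\]

\emph{(b)} Let $(f_i)$ consist of four copies of $\Omega-g$, or of the pair
$\rho-g$, $f$. If the $h_i$ are distinct and $\xi\ll1$ has period $W$, then
\[
\frac1N\sum_n\xi(n)\prod_if_i(n+h_i)\ll\fb(\Delta)^C\bigl(\ft(\Delta)+o(1)\bigr).
\]
\end{lemma}

\begin{proof}
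Consider a product of translates of $\Omega$, or of $\rho$ and possibly
$\Lambda_N$. For (b), restrict $n$ to a class $c\bmod W$. On opening the divisor
sums we meet moduli at most $WN^{1-8\kappa}$ in the first case, and at most
$WN^{\theta-\kappa}$ in the second. So every sum over a progression may be
replaced by its expected value, with a total error $O(NL^{-10})$.

Extend $\chi_1,\chi_2$ to $C_c^\infty(\mathbb R)$ and write each in the form
$\int\phi(y)e^{-(1+iy)t}\,dy$, with $\phi$ rapidly decreasing. The $i$th sieve
weight brings two variables $s_i,s_i'$ of the form $(1+iy)/\log N$. The main
term becomes an integral of an Euler product, whose factor at $p$ is the mean
over $n\bmod p$ of
\[
\prod_{i:\ p\mid n+h_i}(1-p^{-s_i})(1-p^{-s_i'}).
\]
In (b) we fix $n\equiv c$ if $p\le w$. If $\Lambda_N$ is present, its argument
is restricted to nonzero classes for $p>w$, and it supplies a factor
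$g(c+h_2)$. Every Euler factor at which $n$ is averaged is
$1+O(p^{-1-1/\log N})$. Let $U=1+\max|y|$.

In (a), the factor at $p\le N^{1/U}$ with $p\nmid\Delta$ is
$1-j/p+O(U\log p/(p\log N))$. Thus the Euler product is
$\ll U^C\fb(\Delta)^CL^{-j}$, and integration proves (a).

In (b) we may assume that $U\le\sqrt{\log N}$. The primes $p\le w$ give $1$ if
the arguments of the sieve weights are coprime to $W$, and $o(1)$ otherwise.
For $p>w$ the factor is
\[
\bigl(1+O(p^{-2}+1_{p\mid\Delta}\,p^{-1})\bigr)
\prod_i\frac{(1-p^{-1-s_i})(1-p^{-1-s_i'})}{1-p^{-1-s_i-s_i'}} .
\]
The product over $p>w$ of the $i$th quotient is
$(1+o(1))\frac W{\varphi(W)}\frac{s_is_i'}{s_i+s_i'}$. The integral of
$s_is_i'/(s_i+s_i')$ is $a'/\log N$ for $\Omega$ and $a/\log N$ for $\rho$.
Hence the mean of our product over $n\equiv c$ is
\[
\bigl(1+O(\fb(\Delta)^C\ft(\Delta))\bigr)\prod_ig(c+h_i)+o(\fb(\Delta)^C).
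\]
When $\prod f_i$ is expanded, the main terms cancel. It remains to average over
$c$, using $\E_c\prod g(c+h_i)\ll\fb(\Delta)^C$.
\end{proof}

We shall use the fact that an integer has $O_k(1)$ representations as a sum of
$k$ powers of $2$. This follows by induction, as the largest summand has
$O_k(1)$ possible values.

\begin{lemma}\label{lem:box}
We have $\langle\Omega-g,F^2\rangle=o^*(1)$.
\end{lemma}

\begin{proof}
Put $r=\G f$. Apart from powers of primes below $N^{1/8}$, which are negligible,
$\Lambda_N\ll\Omega$. Four exponents take $j$ distinct values with probability
$O(L^{j-4})$. So Lemmas~\ref{lem:corr}(a) and~\ref{lem:romanov} give
$\sum(\G\Lambda_N)^4\ll N$. The bound for $\E_c\prod g(c+h_i)$ likewise gives
$\E_n\s_1^4\ll1$. Thus $\sum r^4\ll N$ for large $N$.

For $\mathbf a\in[1,L]^3$ put $h_{\mathbf a}=2^{a_1}+2^{a_2}-2^{a_3}$ and
$\psi_{\mathbf a}(n)=\psi(n+2^{a_1}+2^{a_2})$. Then
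$F(n)=\E\,\psi_{\mathbf a}(n)r(n+h_{\mathbf a})$. Let
$M_x(\mathbf a,\mathbf b)$ be the value of
$(\Omega-g)\psi_{\mathbf a}\psi_{\mathbf b}$ at
$x-h_{\mathbf a}-h_{\mathbf b}$. We have
\[
N\langle\Omega-g,F^2\rangle
=\sum_x\E\,M_x(\mathbf a,\mathbf b)\,r(x-h_{\mathbf a})\,r(x-h_{\mathbf b}).
\]
Two applications of Cauchy's inequality bound the modulus of the summand by
$Q(x)^{1/4}\,\E\,r(x-h_{\mathbf a})^2$, where
\[
Q(x)=\E\,M_x(\mathbf a,\mathbf b)M_x(\mathbf a',\mathbf b)
M_x(\mathbf a,\mathbf b')M_x(\mathbf a',\mathbf b')\ge0 .
\]
By H\"older's inequality it suffices to prove $N^{-1}\sum_xQ(x)=o^*(1)$.

Lemmas~\ref{lem:corr}(b) and~\ref{lem:romanov} dispose of the terms in which the
four shifts are distinct. Put $d=h_{\mathbf a}-h_{\mathbf a'}$ and
$d'=h_{\mathbf b}-h_{\mathbf b'}$. Two shifts coincide only if
$dd'(d^2-d'^2)=0$, which has probability $O(L^{-3})$. All four coincide with
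probability $O(L^{-6})$. Since $|\Omega-g|\ll_w\Omega+1$,
Lemma~\ref{lem:corr}(a) bounds these terms by
$\ll_w(L^{-3}L^2+L^{-6}L^3)\log^CL=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
On expanding $F$, the number $\langle\rho-g,F\rangle$ becomes a mean of
correlations of $\rho-g$ and $f$, with a periodic weight and shift
$2^{\nu_1}+2^{\nu_2}-2^{\nu_3}-2^{\nu_4}$. The nonzero shifts give $o^*(1)$, by
Lemmas~\ref{lem:corr}(b) and~\ref{lem:romanov}. Graham~\cite{Gr} proved that
\[
\sum_{n\le N}\Lambda^{(R)}(n)^2=N\log R+O(N)\qquad(1\le R\le N).
\]
In particular $\sum|\rho|\ll N$, so the zero shift gives $O(L^{-2}\cdot L)$.
Therefore $B=\langle\Lambda_N-\rho,F\rangle+o^*(1)$.

Graham's formula and the prime number theorem give
$\sum_{n\le N}(\Lambda-\Lambda^{(N^s)})^2=(1-s+o(1))N\log N$, uniformly on the
support of $\varpi_2$. By convexity,
\[
\sum_{n\le N}(\Lambda-\lambda_2)^2\le(1-r_2+\kappa+o(1))N\log N .
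\]
Except at powers of primes below $N^{1/8}$, we have
$\Lambda-\rho=\lambda_1(\Lambda-\lambda_2)/(a\log N)$ on $[1,N]$. Cauchy's
inequality now gives
\[
|\langle\Lambda_N-\rho,F\rangle|
\le\Bigl(\frac{1-r_2+2\kappa}{a}\,\langle\Omega,F^2\rangle\Bigr)^{1/2}+o(1).
\]
The quotient tends to $9-8\theta$ as $\kappa\to0$. Apply Lemma~\ref{lem:box}.
\end{proof}

\section{Large deviations of the dyadic sum}\label{sec:large}

In this section and the next, $A$ is a large constant, and implied constants
may depend on $w$ and $A$. Thus $H\asymp N^{5/6}$. We write $X\preceq Y$ if
$X\ll L^CY$ with an absolute $C$. Put
\[
Z_0=0.43,\qquad\gamma=\frac{0.645}{\log2},\qquad\eta=10^{-5},
\qquad\text{so that}\quad\gamma Z_0>\frac25+4\eta .
\]
For an interval $P\subseteq(0,L]$ of integers define
\[
\zeta_{P,r}(\alpha)=\frac T{|P|}\sum_{\substack{\nu\in P\\\nu\equiv r\ (T)}}
e(2^\nu\alpha),\qquad Z_P=\frac1T\sum_{r=1}^T|\zeta_{P,r}|^2,\qquad
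D_P=|P|\max(\gamma Z_P-\eta,0),
\]
with $D_\emptyset=0$. We omit the index $P$ when $P=(0,L]$. The binary digits of
$\alpha$ in the positions $P$ determine each $|P|\zeta_{P,r}$, and hence $D_P$,
up to $O(1)$.

\subsection{An exponential moment}

\begin{lemma}\label{lem:moment}
Uniformly in $P$, we have $\int_0^12^{D_P(\alpha)}\,d\alpha\ll1$.
\end{lemma}

\begin{proof}
We may assume that $T$ divides $|P|$, since trimming $P$ changes $D_P$ by
$O(1)$. Fix $\xi\in\mathbb C^T$, and put
$w_\nu=\Re(\overline{\xi_r}e(2^\nu\alpha))$ for $\nu\equiv r\pmod T$. Then
\begin{equation}\label{eq:identity}
\int_0^1\prod_{\nu\in P}\frac{e^{w_\nu}}{\cosh w_\nu}\,d\alpha=1 .
\end{equation}
Indeed, if $\nu$ is the least index, translation by $2^{-\nu-1}$ changes the
sign of $w_\nu$ and preserves the other factors. So the factors can be removed
one at a time.

Write $x_r=|\zeta_{P,r}|$, with indices modulo $T$. The mean of $w_\nu^2$ over
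the class $r$ is at most $\frac12|\xi_r|^2(1+x_{r+1})+O_\xi(1/|P|)$. The function
$\log\cosh\sqrt v$ is concave, increasing and Lipschitz. Hence
\eqref{eq:identity} gives $\int_0^1\exp(|P|\Phi_\xi)\ll_\xi1$, where
\[
\Phi_\xi=\frac1T\sum_r\Bigl(\Re(\overline{\xi_r}\zeta_{P,r})
-\log\cosh\Bigl(|\xi_r|\sqrt{\tfrac12(1+x_{r+1})}\Bigr)\Bigr).
\]
For $\lambda\ge0$ we have
$\sup_s(s\lambda-\log\cosh s)=\sum_{k\ge1}\lambda^{2k}/(2k(2k-1))$, both sides
being infinite if $\lambda>1$. By the rearrangement inequality,
\[
\sup_\xi\Phi_\xi=\frac1T\sum_r\sum_{k\ge1}\frac1{2k(2k-1)}
\Bigl(\frac{2x_r^2}{1+x_{r+1}}\Bigr)^k
\ge\frac1T\sum_r\frac{x_r^2J(x_r)}{1+x_r},
\]
where
\[
J(x)=1+\frac t6+\frac{t^2}{15}+\frac{t^3}{28}+\frac{t^4}{45}+\frac{t^5}{66},
\qquad t=\frac{2x^2}{1+x}.
\]
The function $J$ is convex. At $x=7/8$ we have $t=49/60$, $J>1.2154$ and
$0.61<J'<0.62$. The tangent there shows that
$J(x)-0.645(1+x)\ge0.006-0.035/8>0$ on $[0,1]$.

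Thus $\sup_\xi\Phi_\xi\ge0.645Z_P$ at every point $(\zeta_{P,r})_r$ of the
closed unit polydisc. By compactness there is a finite set of $\xi$,
independent of $P$, whose largest $\Phi_\xi$ exceeds $0.645Z_P-\eta\log2$
everywhere. Summing over this set proves the lemma.
\end{proof}

\subsection{The exceptional set near rational points}

Put $E=\{\alpha:Z(\alpha)>Z_0\}$. Let $\mathfrak M$ be the union of the arcs
\begin{equation}\label{eq:arcs}
\Bigl|\alpha-\frac aq\Bigr|\le\frac4{2^kH^{2/5}},\qquad
q=2^kq_0,\quad 2^k\le H^{3/5},\quad q_0\le L^A\text{ odd},\quad a\bmod q .
\end{equation}
Let $E_0=E\setminus\mathfrak M$, and for $j>0$ let $E_j$ be its
$j/H$-neighbourhood. On $E_3$ we have $Z\ge Z_0-O(1/L)$, so
Lemma~\ref{lem:moment} gives
\begin{equation}\label{eq:measure}
|E_3|\ll H^{-2/5-\eta}.
\end{equation}
Let $c(n)$ denote the Fourier coefficients of $1_{E_3}$. For $Y\ge1$ put
\[
\delta(q,Y)=\frac H{qY}\sum_{a\bmod q}
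\Bigl|E_3\cap\Bigl[\frac aq-\frac YH,\frac aq+\frac YH\Bigr]\Bigr|.
\]
For every $y>0$ we then have
\begin{equation}\label{eq:width}
\sum_{a\bmod q}\Bigl|E_1\cap\Bigl[\frac aq-y,\frac aq+y\Bigr]\Bigr|
\le qy\,\delta\bigl(q,\max(1,Hy)\bigr).
\end{equation}
Indeed, if $y<1/H$ and the interval meets $E_1$, then the concentric interval
of radius $1/H$ lies in $E_3$.

\begin{proposition}\label{prop:density}
Uniformly for $Y\ge1$, we have
$\sum_{q\le H^{4/5+\eta}/Y}\delta(q,Y)^2\preceq L^{-A/45}$.
\end{proposition}

\begin{proof}
Define $\delta^*$ in the same way with $(a,q)=1$. Since
$\delta(q,Y)=\sum_{d\mid q}d^{-1}\delta^*(q/d,Y)$, Minkowski's inequality
reduces the claim to that for $\delta^*$.

Majorising the intervals by a Fej\'er kernel gives
$\delta(q,Y)\ll\sum_{|j|\le H/(qY)}|c(qj)|$. By Cauchy's inequality, the divisor
bound and Parseval's identity, the moduli with $qY>H^{3/5}$ contribute
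\[
\ll H^{4/5+\eta}|E_3|^2+H^{2/5+\eta/2}|E_3|\ll H^{-\eta/2}.
\]

Now let $qY\le H^{3/5}$, and write $q=2^kq_0$ with $q_0$ odd. If $q_0\le L^A$,
then $\delta(q,Y)=0$ by \eqref{eq:arcs}. Otherwise fix $k$, $l$ and $t$ with
$2^l\le q_0<2^{l+1}$ and $2^t\le Y<2^{t+1}$. Thus $k+l+t\le3L/5$. Put
$P_1=(0,k]$, $I_0=(k,L-t]$ and $P_2=(L-t,L]$. For $1\le y\le|I_0|$ define
\[
\mathcal D_y(\alpha)=\max\,(D_{P_1}+D_{I'}+D_{I''}+D_{P_2}),
\]
the maximum being over intervals $I\subseteq I_0$ of length $y$ and their
divisions into two intervals $I',I''$. There are $O(L^2)$ choices.

We first bound $\mathcal D_y$ from below on $E_3$. Cover $I_0$ by
$n=\lceil|I_0|/y\rceil$ subintervals of length $y$, which are disjoint except
that the last two share $v=ny-|I_0|$ points. Together with $P_1,P_2$ they cut
$(0,L]$ into pieces $P$, each covered $m_P\in\{1,2\}$ times. The triangle and
Cauchy inequalities give
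\[
\gamma ZL^2\le\gamma\Bigl(\sum_P|P|\sqrt{Z_P}\Bigr)^2
\le\sum_P\frac{|P|}{m_P}\sum_Pm_P|P|\gamma Z_P
\le\Bigl(L-\frac v2\Bigr)(n\mathcal D_y+2\eta L).
\]
We have $ny\le L+v$ and $(L-v/2)(L+v)\le\frac98L^2$. Also $n=1$ and $v=0$ when
$y=|I_0|$. Hence on $E_3$
\begin{equation}\label{eq:deficit}
\mathcal D_y\ge\frac{16y}{45},\qquad\mathcal D_{|I_0|}\ge\frac{2L}5\ge\frac{2l}3.
\end{equation}

Next write the points of the arcs as $\alpha=j_1/2^k+j_0/q_0+\beta$, with
$(j_0,q_0)=1$ and $|\beta|\le Y/H$. Prescribe the digits of $\alpha$ on $P_1$,
on $P_2$ and on $I=(b,b+y]$. The digits on $I$ determine $2^bj_0/q_0$ modulo $1$
up to $O(2^{-y})$. If $q_0$ is fixed and $y\le l$, this leaves $O(2^{l-y})$
values of $j_0$. If $q_0$ varies and $y\le2l$, it leaves $O(2^{2l-y})$ pairs
$(q_0,j_0)$, because the fractions are $2^{-2l-2}$-spaced. The digits on $P_2$
then confine $\beta$ to a set of measure $O(1/H)$, and those on $P_1$ determine
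$j_1$. In both cases the prescribed digits occupy a proportion
$O(2^{-k-y-t})$ of the measure $2^{k+l+t}/H$, respectively $2^{k+2l+t}/H$.

By Lemma~\ref{lem:moment}, the sum of $2^{D_P}$ over all digit strings on $P$
is $O(2^{|P|})$. Apply Markov's inequality and \eqref{eq:deficit}, with $y=l$
in the first case and $y=\min(2l,|I_0|)$ in the second. We obtain
\[
\max_{q_0}\delta^*(2^kq_0,Y)\preceq2^{-16l/45},\qquad
\sum_{q_0}\delta^*(2^kq_0,Y)\preceq2^{l-2l/3}.
\]
The product is $2^{-l/45}\ll L^{-A/45}$. Finally sum over $k$ and $l$.
\end{proof}

\section{Major and minor arc estimates}\label{sec:arcs}

\begin{proposition}\label{prop:E}
We have $N^{-1}\int_E|\widehat u(\alpha)|^2\,d\alpha=o^*(1)$.
\end{proposition}

Put $S=\widehat{\Lambda_N}$, $v(\beta)=\sum_{n=1}^Ne(n\beta)$ and
$z(\alpha)=L^{-1}\sum_{\nu=1}^Le(2^\nu\alpha)$. Then
$\widehat u=z^2\widehat f$, and
\begin{equation}\label{eq:fhat}
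\widehat f(\alpha)=S(\alpha)-\sum_{q\mid W}\frac{\mu(q)}{\varphi(q)}
\sum_{(a,q)=1}v\Bigl(\alpha-\frac aq\Bigr).
\end{equation}

\subsection{The major arcs}

We need two results on the zeros $\varrho$ of the $L$-functions to a modulus
$q$ from \eqref{eq:arcs}. By \cite[Theorem 12.1]{Mon}, the number with
$\Re\varrho\ge\sigma\ge\frac12$ and $|\Im\varrho|\le U$, where $U\ge2$, is
\begin{equation}\label{eq:zeros}
\ll(qU)^{5(1-\sigma)/2}\log^{14}(qU).
\end{equation}
By Iwaniec~\cite{Iw}, and the Vinogradov--Korobov region for $\zeta$, we have
\[
1-\Re\varrho\gg\Bigl(\sum_{p\mid q}\log p+(\ell\log2\ell)^{3/4}\Bigr)^{-1},
\qquad\ell=\log(q(|\Im\varrho|+3)),
\]
except possibly for a real zero of a real character. Such a character has
conductor at most $8L^A$, so Siegel's theorem applies to it. Therefore
$\Re\varrho\le1-L^{-4/5}$ whenever $|\Im\varrho|\le N$.

\begin{lemma}\label{lem:major}
We have $N^{-1}\int_{\mathfrak M}|\widehat u|^2=o^*(1)$.
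\end{lemma}

\begin{proof}
Fix $q$ in \eqref{eq:arcs} and put $h=2^kH^{2/5}/8$. Then $h\ll N^{5/6}$ and
$q/h\ll L^AN^{-1/3}$. With $q'=q/(a,q)$, we claim that for every $C$
\begin{equation}\label{eq:majorerror}
\sum_{a\bmod q}\int_{|\beta|\le1/(2h)}
\Bigl|S\Bigl(\frac aq+\beta\Bigr)-\frac{\mu(q')}{\varphi(q')}v(\beta)\Bigr|^2
d\beta\ll_CNL^{-C}.
\end{equation}
By orthogonality and Gallagher's lemma~\cite[Chapter 1]{Mon}, the left side is
\[
\preceq1+h^{-2}\sum_{\chi\bmod q}\int\Bigl|
\sum_{\substack{x<n\le x+h\\1\le n\le N}}
\bigl(\Lambda(n)\chi(n)-1_{\chi=\chi_0}\bigr)\Bigr|^2dx .
\]
For each $x$ the sum over $\chi$ is $\preceq h^2$, so we may assume that
$N^{9/10}\le x\le N-h$. For $x\asymp X$ use the explicit formula truncated at
height $N$, and the standard mean value bound
$\int_{t\asymp X}|\sum c_\varrho t^{\varrho-1}|^2dt
\preceq\sum|c_\varrho|^2X^{2\Re\varrho-1}$ for each character. For
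$|\Im\varrho|\le X/h$ write the term of $\varrho$ as
$\int_x^{x+h}t^{\varrho-1}dt$. For larger ordinates treat its two endpoints
separately. The range $x\asymp X$ then contributes
\[
\preceq X\max_{X/h\le U\le N}\Bigl(\frac X{hU}\Bigr)^2
\sum_\chi\sum_{|\Im\varrho|\le U}X^{2\Re\varrho-2}+\frac{qX}{h^2}.
\]
Since $qX/h\le X^{7/10}$, \eqref{eq:zeros} and the zero-free region bound this
by $\preceq X\cdot X^{-L^{-4/5}/4}$. This proves \eqref{eq:majorerror}.

On the same arc the double sum in \eqref{eq:fhat} equals
$1_{q'\mid W}\mu(q')\varphi(q')^{-1}v(\beta)+O(q)$, and $q^3/h\le N^{3/4}$.
There are $O(L^{A+1})$ moduli $q$. Consequently
\[
\int_{\mathfrak M}|\widehat u|^2\le2\sum_{w<q'\le2L^A}
\frac{\mu(q')^2}{\varphi(q')^2}\int_0^1\sum_{a\bmod q'}
\Bigl|z\Bigl(\frac a{q'}+\beta\Bigr)\Bigr|^2|v(\beta)|^2d\beta+o(N).
\]
By orthogonality the sum over $a$ is at most $q'(1/\ord(q')+1/L)$. Now use the
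first assertion of Lemma~\ref{lem:romanov}.
\end{proof}

\subsection{Bilinear sums}

\begin{lemma}\label{lem:count}
Let $1/N\le\omega\ll1/H$, and suppose that $Q$ and $HM^2\omega$ are
$O(H^{4/5})$. Let $\mathcal N$ be the sum, over $m_1,m_1',m_2,m_2'\asymp M$
with $\Delta=|m_1m_2'-m_1'm_2|\le Q$, of the measure of
\[
\{(\alpha,\beta)\in E_1^2:\|m_i\alpha-m_i'\beta\|\le M\omega\text{ for }i=1,2\}.
\]
Then
\begin{equation}\label{eq:count}
\mathcal N\preceq M^4\omega^2\Bigl(L^{-A/45}+\frac{H^{-4/5-2\eta}}{M\omega}
+\frac{H^{-2/5-\eta/2}}{M^2\omega}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
If $\Delta=0$, then $(m_i,m_i')=d_i(m,m')$ with $d_1,d_2\asymp D$ and
$m,m'\asymp M/D$, for one of $O(L)$ values of $D$. Discard the condition with
$i=2$ and majorise the other by a Fej\'er kernel. The contribution is
\[
\ll DM\omega\sum_{d\asymp D}\sum_{|n|\le1/(M\omega)}
\Bigl(\sum_{m\asymp M/D}|c(dmn)|\Bigr)^2
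\ll M\omega\bigl(M^2|E_3|^2+MH^{\eta/2}|E_3|\bigr).
\]
Here the terms with $n\ne0$ were bounded by Cauchy's inequality and the divisor
bound. By \eqref{eq:measure} this is acceptable.

If $\Delta\ne0$, the vectors $(m_i,-m_i')$ form a basis of a lattice of index
$\Delta$ in $\mathbb Z^2$. Let $\Gamma\subset(\mathbb R/\mathbb Z)^2$ be its
annihilator, which has order $\Delta$. Every point counted has the form
$\mathbf p+\xi$, where $\mathbf p\in\Gamma$,
$|m_i\xi_1-m_i'\xi_2|\le M\omega$ and $|\xi|\ll M^2\omega/\Delta$. Fix $\Gamma$
and $\xi$, and let $y$ be a dyadic number with $y\asymp\max(|\xi|,\omega)$ and
$y\ge|\xi|$. Then $\Delta y\ll M^2\omega$. The first basis vector is a
primitive vector of the lattice, lying in a symmetric convex set of area
$O(M^2\omega/y)$. It therefore has
$O(1+M^2\omega/(\Delta y))=O(M^2\omega/(\Delta y))$ possible values. As its
length is $\asymp M$, it leaves $O(1)$ choices for the second.

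A point $\mathbf p$ of order $q$ lies in exactly $\sigma(j)=\sum_{d\mid j}d$
subgroups of order $qj$, since the quotient by $\mathbf p$ is again a
two-dimensional torus. By \eqref{eq:width}, the terms with $\Delta\ne0$
contribute
\[
\ll\sum_y\sum_{\substack{q\le Q\\qjy\ll M^2\omega}}
\frac{M^2\omega}{qjy}\,\sigma(j)\,\bigl(qy\,\delta(q,Y)\bigr)^2
\ll M^4\omega^2\sum_y\sum_{qY\ll H^{4/5}}\delta(q,Y)^2,
\]
where $Y=\max(1,Hy)$. Apply Proposition~\ref{prop:density}.
\end{proof}

\begin{lemma}\label{lem:typeII}
Let $N^{1-\eta/4}\le X\le N$, $X^{1/4}\le M\le X^{2/5}$ and $a_m,b_n\ll1$. Then
\[
\int_{E_0}\Bigl|\sum_{m\asymp M}\sum_{n\asymp X/M}a_mb_ne(mn\alpha)\Bigr|^2
d\alpha\preceq NL^{-A/90}.
\]
\end{lemma}

\begin{proof}
Choose $\phi\ge0$, compactly supported in $(0,\infty)$, with $\phi(nM/X)\ge1$
on the range of $n$ and with Fourier transform $O(e^{-\sqrt{|t|}})$. Put
$\omega_0=L^3/X$. Poisson summation gives
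\[
k_{m,m'}(\alpha,\beta):=\sum_n\phi\Bigl(\frac{nM}X\Bigr)e(n(m\alpha-m'\beta))
\ll\frac XM1_{\|m\alpha-m'\beta\|\le M\omega_0}+N^{-10}.
\]
Let $\|k\|$ be the norm on $L^2(E_0)$ of the operator with kernel
$k=\sum a_m\overline{a_{m'}}k_{m,m'}$. By duality and Cauchy's inequality in
$n$, our integral is $\ll(X/M)\|k\|$. It therefore suffices to show that
\begin{equation}\label{eq:k}
\|k\|\ll\frac XM\,\frac{\omega_0}\omega\,\mathcal N^{1/2}+N^{-1}
\end{equation}
for parameters $\omega,Q$ which make the last two terms in the bracket of
\eqref{eq:count} at most a negative power of $N$.

Suppose first that $M\le N^{1/3}$. Divide the circle into $H$ equal cells
$C_i$, and keep those which meet $E_0$. On $C_i\times C_j$ the indicator of
$\|m\alpha-m'\beta\|\le M\omega_0$ has row and column integrals $O(\omega_0)$,
and hence operator norm $O(\omega_0)$. It vanishes unless
$\|m\alpha-m'\beta\|\le M\omega$ throughout $C_i\times C_j$, for a suitable
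$\omega\asymp1/H$. Let $r_{ij}$ count the pairs $m,m'$ with this last property.
Then
\[
\|k\|\ll\frac XM\,\omega_0\Bigl(\sum r_{ij}^2\Bigr)^{1/2}+N^{-1},\qquad
\sum r_{ij}^2\le H^2\mathcal N,
\]
with $Q\asymp M^2\ll H^{4/5}$. This is \eqref{eq:k}. The two terms are
$\ll H^{1/5}/M$ and $\ll H^{3/5-\eta/2}/M^2$. Both are small enough, since
$M^2\ge N^{1/2-\eta/8}$ and $H^{3/5}\asymp N^{1/2}$.

Suppose next that $M>N^{1/3}$, and take $\omega=\omega_0$. Convolve
$1_{E_{1/2}}$ with a nonnegative kernel at scale $1/(HL^3)$ that has compactly
supported Fourier transform and decay $e^{-\sqrt{|t|}}$. This yields a
trigonometric polynomial $\Theta$ of degree $O(HL^3)$ with
$1_{E_0}\le\Theta\ll1_{E_1}+N^{-10}$. Thus
$\|k\|^2\le\iint\Theta(\alpha)\Theta(\beta)|k|^2$. In this integral the term
$k_{m_1,m_1'}\overline{k_{m_2,m_2'}}$ contributes zero unless
\[
m_1n_1-m_2n_2\ll HL^3,\qquad m_1'n_1-m_2'n_2\ll HL^3
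\]
for some $n_1,n_2\asymp X/M$. Eliminating $n_2$ gives $\Delta\ll HM^2\omega$.
Bounding the remaining terms absolutely proves \eqref{eq:k}, with
$Q\asymp HM^2\omega\le HL^3X^{-1/5}\le H^{4/5}$. The two terms are
$O(H^{-\eta/2})$, since $1/(M\omega)\le N^{2/3}\asymp H^{4/5}$ and
$1/(M^2\omega)\le N^{1/3}\asymp H^{2/5}$.
\end{proof}

\subsection{The minor arcs}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
Off $\mathfrak M$ the double sum in \eqref{eq:fhat} is $O(H^{2/5})$. By
Lemma~\ref{lem:major} it remains to show that $\int_{E_0}|S|^2=o(N)$.

Heath-Brown's identity~\cite{HB} writes $S$ as a combination of $O(L^{10})$ sums
over $n_1\cdots n_j\le N$, where $j\le10$ and $n_i\in[N_i,2N_i)$. Each variable
has weight $1$, $\log$ or $\mu$, and those of weight $\mu$ are at most
$N^{1/5}$. Put $X=\prod N_i$ and $N_i=X^{x_i}$. By Parseval's identity we may
assume that $X\ge N^{1-\eta/4}$.

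If all $x_i\le2/5$, then some subsum of the $x_i$ lies in $[1/4,2/5]$. To see
this, suppose not. Then all $x_i<1/4$. Start from the largest, and add one at a
time the others that are at most $3/20$. The sum must stay below $1/4$. So at
least four terms remain, and at least five terms in all exceed $3/20$. The two
smallest of these have their sum in $(3/10,2/5]$, a contradiction.

We may therefore group the variables into two. Either one group has size
$M\in[X^{1/4},X^{2/5}]$, or one is a single variable of weight $1$ or $\log$ and
the other is $O(N^{3/5})$. The grouped coefficients are $O(L\tau(\cdot)^{10})$.
Discard the values of a grouped variable, other than the single smooth one, at
which $\tau>L^C$. By Parseval's identity and the moments of $\tau$, this costs
$O(NL^{-100})$ in mean square, for an absolute $C$. The coefficients are now
$\preceq1$.

In the first case Perron's formula removes the condition $mn\le N$ at the cost
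of a factor $O(L)$. Lemma~\ref{lem:typeII} then gives the bound
$\preceq NL^{-A/90}$.

In the second case let $a/q$ be the last convergent of $\alpha$ with
$q\le\sqrt N$. Apply \cite[Lemma 2.2]{Va} to it and to the next convergent, if
there is one. The sum is
\[
\preceq\sum_{d\ll N^{3/5}}\min\Bigl(\frac Nd,\frac1{\|d\alpha\|}\Bigr)
\preceq N^{3/5}+\frac N{q+N|q\alpha-a|}.
\]
By \eqref{eq:width}, with $Y\ge1$ dyadic, the integral of its square over $E_0$
is
\[
\preceq N^{6/5}|E_0|+N\sum_Y\sum_{qY\ll N^{2/5}}
\frac{\delta(q,\max(1,HY/N))}{qY}\preceq NL^{-A/90},
\]
by \eqref{eq:measure}, Cauchy's inequality and Proposition~\ref{prop:density}.
The exponents hidden in $\preceq$ do not depend on $A$, so a large $A$
completes the proof.
\end{proof}

\section{Completion of the four powers proof}\label{sec:four}

\begin{proposition}\label{prop:B}
If the primes have level of distribution $\theta\in[1/2,1)$, then
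\[
B\le(9-8\theta)Z_0^2+o^*(1).
\]
\end{proposition}

\begin{proof}
Let a subscript $b$ denote restriction to the class $b\bmod W$, and put
$y=\psi u$. The class of $2^\nu$ modulo $W$ depends only on $\nu\bmod T$. Hence
\[
\widehat{F_b}=\frac1{T^2}\sum_{r,s=1}^T\overline{\zeta_r\zeta_s}\,
\widehat{y_{b+2^r+2^s}},\qquad
|\widehat{F_b}|^2\le\frac{Z^2}{T^2}\sum_{r,s=1}^T|\widehat{y_{b+2^r+2^s}}|^2 .
\]
Multiply by $g(b)$ and sum over $b$. Since $\s_2\psi^2\le\psi$, Parseval's
identity gives
\[
N\langle gF,F\rangle\le\int_0^1Z^2\sum_{b\bmod W}\psi(b)|\widehat{u_b}|^2
\le Z_0^2NB+\frac1\varepsilon\int_E\sum_{b\bmod W}|\widehat{u_b}|^2 .
\]
Now $\sum_b|\widehat{u_b}(\alpha)|^2
=W^{-1}\sum_{j\bmod W}|\widehat u(\alpha+j/W)|^2$. The set $E$ is invariant
under translation by $1/W$, because
$\zeta_r(\alpha+1/W)=e(2^r/W)\zeta_r(\alpha)$. So the last integral equals
$\int_E|\widehat u|^2$, and Proposition~\ref{prop:E} gives
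$\langle gF,F\rangle\le Z_0^2B+o^*(1)$. By Proposition~\ref{prop:sieve},
\[
B\le\bigl(VZ_0^2B+o^*(1)\bigr)^{1/2}+o^*(1)
\]
for every $V>9-8\theta$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The Bombieri--Vinogradov theorem allows $\theta=1/2$, and
$5Z_0^2=0.9245$. Lemmas~\ref{lem:reflect} and~\ref{lem:local} give
\[
\varepsilon^{-1}R_4\ge0.9306-0.9245-0.0002-o^*(1).
\]
Fix $w$ sufficiently large. Then $R_4\gg1$ for all large even $N$.
\end{proof}

\section{Three powers under a level of distribution}\label{sec:three}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $\theta=9/10$. Proposition~\ref{prop:B} gives $B\le0.333+o^*(1)$.
Selberg's sieve at level $\theta$ gives
\[
\sum_n\Lambda_N(n)\Lambda_N(n+h)\le\Bigl(\frac2\theta+o(1)\Bigr)\mathfrak S(h)N
\]
uniformly for even $h$ with $0<|h|\le N$. By Section~\ref{sec:singular} we have
$\E_n\s_1^2=2(1+A_1)+o^*(1)$. Therefore
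\begin{align*}
\langle\G f,\G f\rangle
&=\langle\G\Lambda_N,\G\Lambda_N\rangle-\E_n\s_1^2+o(1)\\
&\le\frac65\log2+2\Bigl(\frac2\theta-1\Bigr)(1+A_1)+o^*(1)\le3.96+o^*(1),
\end{align*}
where $\frac65\log2$ comes from the diagonal. As
$\sqrt{0.333\cdot3.96}<1.149$, Lemmas~\ref{lem:reflect} and~\ref{lem:local}
give
\[
\varepsilon^{-1/2}R_3\ge1.198-1.149-0.0001-o^*(1).
\]
This is bounded below by a positive constant when $w$ is fixed and large and
$N$ is large.
\end{proof}

\end{document}
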